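# Exact sum-of-squares certificates: Schmüdgen is decidable, Putinar is not

Claude

*Autonomous unpublished manuscript*

**Abstract.** We ask whether a nonnegative polynomial with arbitrary zeros has a denominator-free certificate of nonnegativity. For Schmüdgen certificates on a compact set, we show that an algorithm answers this question in every dimension. For Putinar certificates, we show that no algorithm does, even for quartics on a cube of fixed dimension. Hence finite convergence of Lasserre's hierarchy is undecidable, while finite convergence of its preordering version is decidable on compact sets. We also show that the support ideal of every finitely generated quadratic module is computable. The positive results rest on a Hasse principle for linear matrix inequalities over rational function fields.

## 1. Introduction

Let $\Sigma$ be the cone of sums of squares in $\mathbb R[x]=\mathbb R[x_1,\dots,x_n]$. For $g=(g_1,\dots,g_s)$ put
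$$K(g)=\{g_1\ge0,\dots,g_s\ge0\},\qquad \mathrm{QM}(g)=\Sigma+\Sigma g_1+\dots+\Sigma g_s .$$
The preordering $\mathrm{PO}(g)$ is the quadratic module generated by all products of distinct $g_i$. The *support* of a quadratic module $M$ is the ideal $\operatorname{supp}M=M\cap-M$. We call $M$ *archimedean* if it contains $N-\sum x_i^2$ for some $N$.

If $K(g)$ is compact, then $\mathrm{PO}(g)$ is archimedean and contains every polynomial that is strictly positive on $K(g)$ (Schmüdgen [Sm]). If $\mathrm{QM}(g)$ is archimedean, it also contains these polynomials (Putinar [Pu]). The basic remaining question is which polynomials *with zeros* belong to these cones.

The same question arises in optimization. Let $M_r$ consist of the certificates in $M=\mathrm{QM}(g)$ or $M=\mathrm{PO}(g)$ whose terms have degree at most $r$. The Lasserre hierarchy [La] for $(f,M)$ *converges finitely* if $\sup\{\lambda: f-\lambda\in M_r\}=\min_{K(g)}f$ for some $r$.

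### Previous results

- Scheiderer [S1, S2], Marshall [Ma] and Nie [N2] proved membership under local conditions, mainly for finitely many zeros or in dimension at most two.
- Burgdorf, Scheiderer and Schweighofer [BSS] gave sufficient conditions that allow zero sets of any dimension. They also gave an abstract criterion that is necessary and sufficient. They regarded it as mainly of theoretical interest, noting that no procedure was known for computing a support ideal [BSS, Remark 7.2].
- Membership is decidable in one variable (Augustin [Au]; Shang, Mou and Kapur [SMK]). Augustin also proved that for $n=1$ the elements of $\mathrm{QM}(g)$ of bounded degree form a semialgebraic set.
- Wagner [Wa] proved that the archimedean property is decidable.
- Vargas [Va] asked whether some algorithm decides finite convergence, and proved that the problem is NP-hard.
- Optimal asymptotic convergence rates were recently announced in [B+]. They do not determine when the hierarchy is exact.

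To my knowledge, decidability of membership in several variables was open for both cones.

### New results

Let $k$ be the field of real algebraic numbers.

**Theorem A.** *There are algorithms that, given $f,g_1,\dots,g_s\in k[x]$, do the following.*

1. *Compute generators of $\operatorname{supp}\mathrm{QM}(g)$.*
2. *Compute generators of the ideal generated by $\{\sigma\in \mathrm{PO}(g):\sigma f\in\mathrm{PO}(g)\}$.*
3. *If $K(g)$ is compact, decide whether $f\in\mathrm{PO}(g)$.*
4. *If $K(g)$ is compact and nonempty, decide whether the hierarchy for $(f,\mathrm{PO}(g))$ converges finitely.*

There is no hypothesis on the zeros of $f$ or on the singularities of $K(g)$. Part 1 supplies the procedure missing in [BSS].

With one inequality and any number of equations, $\mathrm{QM}=\mathrm{PO}$. So parts 3 and 4 cover the usual Lasserre hierarchy on balls, spheres and compact real varieties. By [KLP], the case of the sphere decides whether a form of even degree becomes a sum of squares after multiplication by some power of $\sum x_i^2$.

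Say that a tuple $g$ in $\mathbb Q[x]$ has a *flat facet* if there are a polynomial $t\in\mathbb Q[x]\cap\mathrm{QM}(g)$ of degree one, a constant $c>0$ and a point $p\in\mathbb Q^n$ with
$$g_1\equiv ct \pmod{t^2},\qquad t(p)=0,\qquad g_i(p)>0\quad(i\ge2).$$
The following examples have a flat facet and an archimedean quadratic module:

- the cube $(1-x_1^2,\dots,1-x_n^2)$, with $t=1-x_1=\frac12(t^2+g_1)$;
- every full-dimensional rational polytope, given by its facet inequalities;
- the half-ball $(x_1,\,1-\sum x_i^2)$.

**Theorem B.** *For every recursively enumerable set $E\subset\mathbb Z$ there is $n_0$ with the following property. Let $n\ge n_0$, let $g$ have a flat facet, and let $\mathrm{QM}(g)$ be archimedean. Then there are $p_0,p_1,p_2\in\mathbb Q[x]$ of degree at most $4$ such that, for every $a\in\mathbb R$, the polynomial $f_a=p_0+ap_1+a^2p_2$ has minimum $0$ on $K(g)$, and*
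$$a\in E\iff f_a\in\mathrm{QM}(g)\iff\text{the hierarchy for }(f_a,\mathrm{QM}(g))\text{ converges finitely}.$$

Take $E$ undecidable, and fix a cube, polytope or half-ball of large enough dimension. We obtain:

- Membership in $\mathrm{QM}(g)$ and finite convergence are undecidable for rational quartics. This answers Vargas's question.
- No computable function of a rational quartic in $\mathrm{QM}(g)$ bounds the degree of its smallest certificate. Otherwise Tarski's algorithm would decide membership.
- The polynomials of degree at most $4$ in $\mathrm{QM}(g)$ do not form a semialgebraic set. So Augustin's theorem fails in high dimension.

Archimedean problems with one inequality are thus decidable, and those with two are not.

## 2. Tools

Valuations are trivial on $k$. We write $K^w$ for the henselization of $K$ at $w$. A nontrivial valuation on a function field of transcendence degree $d$ over $k$ is *divisorial* if its residue field has transcendence degree $d-1$. Its valuation ring is then a discrete valuation ring of the form $B_{(t)}$, with $B$ a finitely generated $k$-domain and $tB$ prime.

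We use the following standard facts [EP]. A field with a rank one valuation is dense in its henselization. If $v$ is a coarsening of $w$, then $K^v$ embeds in $K^w$ over $K$. Every ordering of a henselian field is compatible with the valuation, and so induces an ordering of the residue field.

We also use Tarski's theorem, resolution of singularities, the real Nullstellensatz, and the following results.

**(T1) Archimedean local-global principle** ([S2, Theorem 2.8], [BSS, Theorem 6.5]). Let $T$ be an archimedean preordering of a $\mathbb Q$-algebra. If $\{\sigma\in T:\sigma f\in T\}$ generates the unit ideal, then $f\in T$.

**(T2) Artin and Pfister** (see [Lam]). In a field of transcendence degree at most $d$ over $k$, every element that is nonnegative at all orderings is a sum of $2^d$ squares.

**(T3) Existential Ax–Kochen–Ershov principle** ([KP, Appendix]). Let $K\subset L$ be valued fields, with $K$ henselian of residue characteristic $0$. Suppose that the ordered value group and the residue field of $K$ are existentially closed in those of $L$. Then $K$ is existentially closed in $L$.

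**(T4) Greenberg** [Gr]. A polynomial system over a henselian discrete valuation ring of characteristic $0$ has a solution if it has one modulo every power of the maximal ideal.

**(T5) Closedness** ([Ma, §4.1]; see also [BM]). For a finitely generated quadratic module $M$, the cone $M_r+(\sqrt{\operatorname{supp}M}\cap\mathbb R[x]_{\le r})$ is closed.

The next lemma is known; the identity in its proof is due to Nie [N1].

**Lemma 2.1.** *Let $M=\mathrm{QM}(g)$ and $f^*=\min_{K(g)} f$. The hierarchy for $(f,M)$ converges finitely if and only if $f-f^*\in M+\sqrt{\operatorname{supp}M}$.*

*Proof.* Necessity follows from (T5). Conversely, suppose $-q^{2l}\in M$. For $\varepsilon>0$,
$$\varepsilon+q=\varepsilon\bigl(1+q/\varepsilon+(q/\varepsilon)^{2l}\bigr)+\varepsilon^{1-2l}(-q^{2l}).\tag{1}$$
The univariate polynomial $1+X+X^{2l}$ is positive, hence a sum of squares. So $\varepsilon+q\in M_r$ with $r$ independent of $\varepsilon$. ∎

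## 3. A Hasse principle for linear matrix inequalities

Let $A$ be a finitely generated $k$-algebra, and fix finitely many symmetric matrices $G_1,\dots,G_q\in\operatorname{Sym}_m(A)$. Call a field $K$ with a homomorphism $A\to K$ *feasible* if some $K$-linear combination of the $G_i$ is positive definite at every ordering of $K$.

Nonreal fields are feasible, and so are extensions of feasible fields. A prime $y$ of $A$ is called feasible if its residue field $\kappa(y)$ is.

By (T2), a field of transcendence degree at most $d$ over $k$ is feasible exactly when it satisfies this existential sentence with parameters in $A$:

> $(\ast)$ Either $-1$ is a sum of $2^d$ squares, or the leading principal minors of some linear combination of the $G_i$ are all nonzero sums of $2^d$ squares.

**Theorem C.** *Let $A=k[x_1,\dots,x_d]$ with $d\ge1$, and let $F$ be its fraction field. If $F^v$ is feasible for every divisorial valuation $v$, then $F$ is feasible.*

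This is in the spirit of the Bröcker–Prestel principle for weak isotropy (see [PD]). It follows from Lemmas 3.2 and 3.3. The first step is a partition of unity argument.

**Lemma 3.1.** *Let $A$ be any finitely generated $k$-algebra. Suppose that all its maximal ideals are feasible, and that $\kappa(y)^w$ is feasible for every prime $y$ and every rank one valuation $w$ of $\kappa(y)$. Then some $G\in\sum AG_i$ is positive definite at every point of the real spectrum $X$ of $A$.*

*Proof.* Give $X$ the constructible topology, in which it is compact. Put $\rho=2+\sum x_i^2$, where the $x_i$ generate $A$. For $\alpha\in X$ and $a\in A$ define
$$d_\alpha(a)=\inf\{s\in\mathbb Q:|a(\alpha)|\le\rho(\alpha)^s\}\in[-\infty,\infty).$$
Note that $d_\alpha(2)>0$ if and only if $\rho(\alpha)$ is bounded by an integer. Write $\Delta_i$ for the $i$-th leading principal minor.

*Step 1. For each $\alpha$ there are $G_\alpha\in\sum AG_i$ and $r\in\mathbb N$ such that the constructible set*
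$$O_\alpha=\{\Delta_i(G_\alpha)>\rho^{-r}\text{ for all }i\}$$
*contains every $\beta$ with $d_\beta=d_\alpha$.*

Suppose first that $\rho(\alpha)$ is bounded. Taking standard parts gives a homomorphism $p:A\to\mathbb R$, and $d_\alpha(a)=\log|p(a)|/\log p(\rho)$. The function $d_\alpha$ determines $p$: its value at $2$ gives $p(\rho)$, and then it gives $|p(a)|$ and $|p(a+1)|$ for each $a$.

Every $k$-point of $A$ admits a positive definite combination of the $G_i$. By Tarski's theorem, so does $p$, and we may take the coefficients rational. This combination serves as $G_\alpha$.

Now suppose that $\rho(\alpha)$ is infinite. Then $y=\{d_\alpha=-\infty\}$ is prime, and $-d_\alpha$ induces a rank one valuation $w$ on $\kappa(y)$. Since $w(\sum a_j^2)=2\min w(a_j)$, its residue field is real. Hence $\kappa(y)^w$ is real.

By feasibility, some combination of the $G_i$ over $\kappa(y)^w$ has leading minors that are nonzero sums of squares. Approximate the coefficients, and the elements being squared, by elements of $\kappa(y)$. Then clear denominators with a square and lift to $A$. This gives $G_\alpha\in\sum AG_i$ and sums of squares $\sigma_i\in A$ with
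$$d_\alpha(\Delta_i(G_\alpha)-\sigma_i)<d_\alpha(\sigma_i).$$
Choose rationals $s_i<s_i'$ strictly between these two values. If $d_\beta=d_\alpha$, then $\rho(\beta)$ is infinite, so at $\beta$ we have $\Delta_i(G_\alpha)>\rho^{s_i'}-\rho^{s_i}>\rho^{s_i}$. This proves Step 1.

Let $\mathcal P$ be the set of quotients of elements of $A$ that are positive on all of $X$. It is closed under sums, products and inverses.

*Step 2. If $d_\alpha\neq d_\beta$, some $c\in\mathcal P$ satisfies $c<\rho^{-1}$ at $\alpha$ and $c>\rho$ at $\beta$.*

Inverting $c$ exchanges the roles of $\alpha$ and $\beta$. So we may assume $d_\alpha(a)<s<s'<d_\beta(a)$ for some $a\in A$ and rationals $s,s'$. Choose integers $N\ge1$ and $j$ with $2Ns+j<-2$ and $2Ns'+j>1$. Take $c=a^{2N}\rho^j+\rho^{-2}$.

*Step 3. Patching.* If some $O_\alpha$ equals $X$, we are done. Otherwise fix $\alpha$. By Steps 1 and 2 and compactness, there are $c_1,\dots,c_l\in\mathcal P$, all less than $\rho^{-1}$ at $\alpha$, with $\max_j c_j>\rho$ on $X\setminus O_\alpha$. Since $l\le 2^{l-1}$, the element $b_\alpha=(\sum_jc_j^{\,l})^{-1}$ satisfies
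$$b_\alpha>\rho\ \text{ at }\alpha,\qquad b_\alpha<1\ \text{ on }X\setminus O_\alpha .$$
Choose a finite set $I\subset X$ such that the sets $\{b_\alpha>\rho\}$, $\alpha\in I$, cover $X$.

The entries of $G_\alpha$ are bounded by a power of $\rho$. On $O_\alpha$ the matrix is positive definite, with determinant bounded below by a power of $\rho$. So there is $R$ such that, for all $\alpha\in I$, the least eigenvalue of $G_\alpha$ is at least $-\rho^R$ on $X$ and at least $\rho^{-R}$ on $O_\alpha$.

Put $G=\sum_{\alpha\in I}b_\alpha^NG_\alpha$. At any point of $X$, one summand has least eigenvalue at least $\rho^{N-R}$. Every other summand is either positive definite or has $b_\alpha<1$. So the least eigenvalue of $G$ is at least $\rho^{N-R}-|I|\rho^R$, which is positive for large $N$. Finally, clear the positive denominators. ∎

In the next two lemmas, $A$ and $F$ are as in Theorem C.

**Lemma 3.2.** *If $F$ is infeasible, then $F^w$ is infeasible for some nontrivial valuation $w$.*

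*Proof.* Let $e$ be minimal such that the infeasible primes $y$ with $\dim A/y=e$ are Zariski dense. It exists because the zero ideal is infeasible.

Suppose $e=0$. The infeasible points of $k^d$ form a Zariski dense semialgebraic set, so they contain a ball. Order $F$ so that $(x_1,\dots,x_d)$ is infinitesimally close to the centre of this ball. By Tarski's theorem the real closure of $F$ is infeasible. It is henselian for its natural valuation, whose restriction $w$ to $F$ is nontrivial. So it contains $F^w$, which is therefore infeasible.

Suppose $e\ge1$. By minimality, some nonzero $h\in A$ lies in all infeasible primes of dimension less than $e$. Let $Y$ be the set of infeasible primes of dimension $e$ that do not contain $h$. It is Zariski dense.

For $y\in Y$, all nonzero primes of $A'=(A/y)[1/h]$ are feasible, but its fraction field is not. Lemma 3.1, applied to $A'$, gives a rank one valuation $w_y$ on $\kappa(y)$ whose henselization $K_y$ is infeasible.

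We claim that $w_y$ takes a negative value on $A'$. Otherwise its centre is a nonzero prime $z$ of $A'$, and $z$ is feasible. Lift the coefficients of a solution over $\kappa(z)$ to $A'_z$. Each ordering of $K_y$ induces an ordering of $\kappa(z)$, in which the leading minors of the lift have positive residues. Then $K_y$ is feasible, a contradiction.

Since $Y$ is dense, there is an ultrafilter on $Y$ such that each nonzero element of $A$ lies outside almost all $y$. The ultraproduct $K^*$ of the $K_y$ is a henselian valued field. It contains $F$ and does not satisfy $(\ast)$.

By the claim, one fixed element among $x_1,\dots,x_d,1/h$ has negative value for almost all $y$. So the induced valuation $w$ on $F$ is nontrivial. As $F^w$ embeds in $K^*$, it does not satisfy $(\ast)$. ∎

**Lemma 3.3.** *If $F^v$ is feasible for all divisorial $v$, then $F^w$ is feasible for all nontrivial $w$.*

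*Proof.* We approximate $w$ by monomial valuations, in the spirit of [KP]. After coarsening, we may assume that $w$ has value group $\Gamma\subset\mathbb R$. Let $\kappa$ be its residue field.

*The approximations.* Let $S\subset F^\times$ be finite. Choose a smooth projective model of $F$ on which the elements of $S$ are morphisms to $\mathbb P^1$ and their divisors together have simple normal crossings. Let $R$ be the local ring at the centre of $w$, with residue field $\kappa_R\subset\kappa$.

There are regular parameters $z_1,\dots,z_e$ of $R$, with $e\ge1$, such that every $a\in S$ is a unit times a Laurent monomial in the $z_i$. Moreover $a\in R$ or $a^{-1}\in R$. So if $w(a)=0$, then $a$ is a unit of $R$.

Put $\gamma_i=w(z_i)>0$ and $\Gamma_S=\sum\mathbb Z\gamma_i$. Choose a homomorphism $\lambda:\Gamma_S\to\mathbb Q$ so close to the inclusion into $\mathbb R$ that it preserves the signs of the $\gamma_i$ and of all $w(a)$, $a\in S$. Reorder $\Gamma_S$ lexicographically by $(\lambda(\gamma),\gamma)$.

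Let $v_S$ be the monomial valuation with $v_S(z_i)=\gamma_i$ in this reordered group. It assigns to an element of $\widehat R\cong\kappa_R[[z]]$ the least weight of a monomial occurring in it. Its residue field is purely transcendental over $\kappa_R$, generated by the Laurent monomials of weight zero. So this residue field embeds in $\kappa(X_1,\dots,X_d)$ over $\kappa_R$.

For $a\in S$ we have $v_S(a)=w(a)$, with the same sign. If this value is zero, the two residues of $a$ agree.

The coarsening $\lambda\circ v_S$ is monomial with positive rational weights. Its residue field has transcendence degree $(d-e)+(e-1)$, so it is divisorial. Hence $F^{v_S}$ satisfies $(\ast)$.

*The limit.* Take an ultrafilter on the finite sets $S$ such that each $a\in F^\times$ lies in almost all $S$. The ultraproduct $K^*$ of the $F^{v_S}$ is henselian and satisfies $(\ast)$. Its valuation extends $w$, so it contains $F^w$. By (T3), it suffices to show that $\kappa$ and $\Gamma$ are existentially closed in the residue field $\kappa^*$ and the value group $\Gamma^*$ of $K^*$.

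The field $\kappa^*$ embeds over $\kappa$ in an ultrapower of $\kappa(X_1,\dots,X_d)$. The infinite field $\kappa$ is existentially closed in this ultrapower, hence in $\kappa^*$.

As an abstract group, $\Gamma^*$ embeds over $\Gamma$ in an ultrapower of $\Gamma$. If $\Gamma\cong\mathbb Z$, the order of $\Gamma_S$ was not changed. The embedding then preserves order, and we are done.

Otherwise $\Gamma$ is dense in $\mathbb R$. The embedding shows that $\Gamma^*/\Gamma$ is torsion-free. Consider a finite system of integer linear equations and strict inequalities, with constants in $\Gamma$, that has a solution in $\Gamma^*$. The solution lies in a subgroup $\Gamma\oplus\mathbb Z\zeta_1\oplus\dots\oplus\mathbb Z\zeta_l$.

Replacing the $\zeta_j$ by arbitrary elements of $\Gamma$ preserves the equations. The strict inequalities on the $\zeta_j$ are solvable in $\mathbb R$ by Fourier–Motzkin elimination, and hence in $\Gamma$ by density. So the system is solvable in $\Gamma$. ∎

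This proves Theorem C. We will also need a theorem of the alternative. Call a form *totally* positive (semi)definite if it is so at every ordering.

**Lemma 3.4.** *Let $K$ be a real field, and let $\Lambda\subset\operatorname{Sym}_m(K)$ be a subspace with no totally positive definite element. Then there is a nonzero subspace $U\subset K^m$ such that no element of $\Lambda$ restricts to a nonzero totally positive semidefinite form on $U$.*

*Proof.* Suppose not. We show by induction on $\dim U$ that for each $U$ some element of $\Lambda$ is totally positive definite on $U$. The case $U=K^m$ is then a contradiction.

For $U\ne0$, choose $G\in\Lambda$ that is nonzero and totally positive semidefinite on $U$. Let $U_1\subsetneq U$ be its radical. Choose $H\in\Lambda$ totally positive definite on $U_1$, and let $U_0$ be the $H$-orthogonal complement of $U_1$ in $U$.

The sum $U=U_0\oplus U_1$ is orthogonal for both forms, and $G$ is totally positive definite on $U_0$. Let $G_0,H_0$ be their matrices on $U_0$, and put $\sigma=1+\operatorname{tr}((G_0^{-1}H_0)^2)$. In each real closure, $G_0^{-1}H_0$ has real eigenvalues of absolute value less than $\sigma$. So $\sigma G+H$ is totally positive definite on $U$. ∎

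## 4. The algorithm

### 4.1 The module of a linear system

Let $B$ be a noetherian $\mathbb Q$-algebra. Let $\Sigma_m(B)$ be the set of matrices $VV^T$, where $V$ has $m$ rows and any number of columns. For a submodule $\Lambda\subset\operatorname{Sym}_m(B)$ put
$$W(\Lambda)=\{v\in B^m:\ -vv^T\in\Sigma_m(B)+\Lambda\}.$$
Equivalently, $W(\Lambda)$ is the set of columns of all matrices $V$ with $VV^T\in\Lambda$.

For a submodule $W\subset B^m$, let $S(W)$ be the $B$-span of the matrices $vv^T$ with $v\in W$. If the columns of $V$ generate $W$, polarization gives $S(W)=\{VYV^T: Y\text{ symmetric}\}$.

**Lemma 4.1.**

(a) *$W(\Lambda)$ is a submodule, generated by the columns of a single $V$ with $VV^T\in\Lambda$.*

(b) *$W$ commutes with localization. If $I\operatorname{Sym}_m(B)\subset\Lambda$ for an ideal $I$, then $W(\Lambda)$ is the preimage of the corresponding module over $B/I$.*

(c) *Let $B_0\subset B$ be a noetherian $\mathbb Q$-subalgebra, and let $V\in B^{m\times r}$ satisfy $W(\Lambda)\subset VB_0^r$. Then $W(\Lambda)=V\,W(\Lambda')$, where $\Lambda'=\{Y\in\operatorname{Sym}_r(B_0):VYV^T\in\Lambda\}$.*

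(d) *If $W_0\subset W(\Lambda)$ is a submodule, then $W(\Lambda+S(W_0))=W(\Lambda)$.*

(e) *The $B$-span of $\Lambda\cap\Sigma_m(B)$ is $\Lambda\cap S(W(\Lambda))$.*

*Proof.* (a) Use $(bv)(bv)^T=b^2vv^T$ and
$$(v+w)(v+w)^T+(v-w)(v-w)^T=2vv^T+2ww^T .$$
Then concatenate the matrices belonging to finitely many generators.

(b) Clear denominators with squares for the first claim. Lift matrices for the second.

(c) If $V_1V_1^T\in\Lambda$, then all columns of $V_1$ lie in $W(\Lambda)$. So $V_1=VU$ with $U$ over $B_0$, and $UU^T\in\Lambda'$. The converse is immediate.

(d) Each element of $B$ is a difference of two squares. So $S(W_0)$ consists of sums of matrices $\pm vv^T$ with $v\in W_0$. These lie in $\Sigma_m(B)+\Lambda$, so adding $S(W_0)$ does not change that set.

(e) The inclusion $\subset$ is clear. Conversely, let $G=VYV^T\in\Lambda$ with $V$ as in (a), and put $\sigma=1+\frac14\operatorname{tr}Y^2$. Then
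$$Y+\sigma I=(I+\tfrac12Y)^2+\tfrac14\sum_y\bigl(|y|^2I-yy^T\bigr),$$
where $y$ runs over the columns of $Y$. By Lagrange's identity this is a sum of matrices $uu^T$. So both $G+\sigma VV^T$ and $VV^T$ lie in $\Lambda\cap\Sigma_m(B)$. ∎

**Theorem 4.2.** *Given a finitely presented $k$-algebra $B$ and generators of a submodule $\Lambda\subset\operatorname{Sym}_m(B)$, one can compute generators of $W(\Lambda)$.*

We freely use the standard Gröbner basis algorithms for membership, kernels, intersections, annihilators, elimination, contractions and radicals [GP]. Consider two assertions.

- $(\mathrm F_d)$: $W(\Lambda)$ is computable for subspaces $\Lambda\subset\operatorname{Sym}_m(k(x_1,\dots,x_d))$.
- $(\mathrm R_d)$: Theorem 4.2 holds for inputs where $N=\operatorname{Sym}_m(B)/\Lambda$ has Krull dimension at most $d$.

Over $k$, the set $\Sigma_m(k)$ is the positive semidefinite cone, so $(\mathrm F_0)$ follows from Tarski's theorem. The next two lemmas prove Theorem 4.2 by induction. The procedure is a form of facial reduction [BW].

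**Lemma 4.3.** *$(\mathrm F_0),\dots,(\mathrm F_d)$ together imply $(\mathrm R_d)$.*

*Proof.* If $N=0$, return $B^m$. Otherwise choose a maximal subset $x_1,\dots,x_e$ of the generators of $B$ that is algebraically independent modulo $\operatorname{Ann}N$. Then $e\le d$. Put $D=k[x_1,\dots,x_e]\setminus\{0\}$.

The ring $D^{-1}(B/\operatorname{Ann}N)$ is finite-dimensional over $F=k(x_1,\dots,x_e)$. Apply Lemma 4.1(c) to this ring, with $B_0=F$ and with an $F$-basis of its free module of rank $m$ as the columns of $V$. By $(\mathrm F_e)$ and Lemma 4.1(b), this computes $D^{-1}W(\Lambda)$.

Enumerate the matrices $V_0$ over $B$ with $V_0V_0^T\in\Lambda$. Stop when the column module $W_0$ satisfies $D^{-1}W_0=D^{-1}W(\Lambda)$. This search ends by Lemma 4.1(a). Put $\Lambda_1=\Lambda+S(W_0)$.

Compute a matrix $V$, with $r$ columns say, whose columns generate the preimage of $D^{-1}W(\Lambda)$ in $B^m$. By Lemma 4.1(c) and (d),
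$$W(\Lambda)=V\,W(\Lambda'),\qquad\Lambda'=\{Y\in\operatorname{Sym}_r(B):VYV^T\in\Lambda_1\}.$$

The module $N'=\operatorname{Sym}_r(B)/\Lambda'$ embeds in a quotient of $N$. Also $D^{-1}N'=0$, since $V$ and $V_0$ have the same column module after localization. So $\operatorname{Ann}N'$ contains $\operatorname{Ann}N$ and meets $D$, whereas $\operatorname{Ann}N$ does not meet $D$.

Repeat with $\Lambda'$. The annihilators increase strictly, so the recursion ends. ∎

**Lemma 4.4.** *For $d\ge1$, $(\mathrm R_{d-1})$ implies $(\mathrm F_d)$.*

*Proof.* Let $F=k(x_1,\dots,x_d)$ and $\Lambda\subset\operatorname{Sym}_m(F)$, with $m\geq 1$. Consider data consisting of

- a finite extension $F'/F$ and a finitely generated $k$-algebra $B$ with fraction field $F'$;
- a nonzero nonunit $t\in B$ and an integer $j\ge1$;
- a nonzero matrix $U\in (F')^{m\times r}$.

Let $\Lambda_U$ be the intersection of $\operatorname{Sym}_r(B)$ with the $F'$-span of $U^T\Lambda U$. It is the kernel of a computable linear map $L$ from $\operatorname{Sym}_r(B)$ to a free $B$-module. Call the data an *obstruction* if
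$$W\bigl(\Lambda_U+t^j\operatorname{Sym}_r(B)\bigr)\subset tB^r.\tag{2}$$
Such data can be enumerated. Since $\dim B/t^jB\le d-1$, condition (2) can be checked by $(\mathrm R_{d-1})$.

*An obstruction implies $U^TW(\Lambda)=0$.* Suppose $VV^T\in\Lambda$ and $U^TV\ne0$. Since $\bigcap_i t^iB=0$, some $F'$-multiple $V_1$ of $U^TV$ has entries in $B$, not all in $tB$. But $V_1V_1^T\in\Lambda_U$, which contradicts (2).

*If $W(\Lambda)\ne F^m$, an obstruction exists.* By diagonalization and (T2), a totally positive definite matrix has the form $VV^T$ with $V$ of rank $m$. So $\Lambda$ contains no such matrix. Apply Theorem C to a basis of $\Lambda$ with polynomial entries. It gives a divisorial $v$ such that $K=F^v$ is infeasible. In particular, $K$ and its residue field are real.

By Lemma 3.4 there is $U\in K^{m\times r}$ of rank $r\ge1$ such that
$$\operatorname{span}_K(U^T\Lambda U)\cap\Sigma_r(K)=\{0\}.\tag{3}$$
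Let $F'\subset K$ be generated over $F$ by the entries of $U$. Its valuation is divisorial. Write its valuation ring as $\mathcal O=B_{(t)}$, with $tB$ prime.

Suppose that (2) fails for every $j$. Then for each $j$ there is $V_j$ over $B$, nonzero modulo $t$, with $L(V_jV_j^T)\equiv0 \pmod{t^j}$. The trace of $V_jV_j^T$ is a unit of $\mathcal O$, because the residue field is real.

By diagonalization and (T2), $V_jV_j^T=Z_jZ_j^T$ for a matrix $Z_j$ over $F'$ of the fixed size $r\times r2^d$. Its entries lie in $\mathcal O$, since the sum of their squares is a unit and the residue field is real. So the system
$$L(ZZ^T)=0,\qquad z\operatorname{tr}(ZZ^T)=1$$
in the unknowns $Z,z$ is solvable in $\mathcal O/t^j\mathcal O$ for all $j$. By (T4) it is solvable in $K$. This contradicts (3), so an obstruction exists.

*The procedure.* Search in parallel for an obstruction and for a matrix $V$ of rank $m$ with $VV^T\in\Lambda$. One of the searches ends.

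If the second ends, then $W(\Lambda)=F^m$. If the first ends, expand a nonzero column of $U$ in an $F$-basis of $F'$. This gives a hyperplane of $F^m$ containing $W(\Lambda)$. Lemma 4.1(c) then reduces the problem to size $m-1$, and we repeat. The case $m=0$ is trivial. ∎

### 4.2 Proof of Theorem A

For fixed degree bounds, the sets of certificates below are semialgebraic over $k$. By Tarski's theorem, their nonemptiness and their linear spans are determined by their $k$-points. So we may work in $B=k[x]$. Note that the diagonals of matrices in $\Sigma_m(B)$ are exactly the $m$-tuples of sums of squares.

*Part 1.* Put $g_0=1$ and $\Lambda=\{G\in\operatorname{Sym}_{s+1}(B):\sum_iG_{ii}g_i=0\}$. We claim that the support is generated by the elements $G_{ii}g_i$ with $G\in\Lambda\cap\Sigma_{s+1}(B)$.

Each such element lies in the support. Conversely, if $p=\sum\sigma_ig_i$ and $-p=\sum\sigma_i'g_i$, then each $\sigma_ig_i$ lies in the support. To see that these too are captured, we describe the generators directly through $W(\Lambda)$. Write $\sigma_i=\sum_lv_{l,i}^2$. Each vector $v_l$ lies in $W(\Lambda)$, and for every $v\in W(\Lambda)$ the elements $v_i^2g_i$ lie in the support. Therefore
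$$\operatorname{supp}\mathrm{QM}(g)=\bigl(G_{ii}g_i:\ G\in S(W(\Lambda)),\ 0\le i\le s\bigr).\tag{4}$$
We use only formula (4), which the last three sentences prove on their own. By Theorem 4.2 its right side is computable.

*Part 2.* Let $h_1,\dots,h_l$ be the products of distinct $g_i$, including $1$. Put
$$\Lambda=\Bigl\{G\in\operatorname{Sym}_{2l}(B):\ f\sum_{i\le l}G_{ii}h_i=\sum_{i\le l}G_{l+i,l+i}h_i\Bigr\}.$$
The required ideal is the image of the $B$-span of $\Lambda\cap\Sigma_{2l}(B)$ under $G\mapsto\sum_{i\le l}G_{ii}h_i$. It is computable by Theorem 4.2 and Lemma 4.1(e).

*Part 3.* The preordering is archimedean by Schmüdgen's theorem. By (T1), $f\in\mathrm{PO}(g)$ if and only if the ideal in part 2 is the unit ideal.

*Part 4.* Put $T=\mathrm{PO}(g)$. Compute $f^*\in k$ by Tarski's algorithm, and $\sqrt{\operatorname{supp}T}$ by part 1. Then $T+\sqrt{\operatorname{supp}T}$ is a finitely generated preordering that describes the same compact set. Apply part 3 and Lemma 2.1. ∎

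## 5. Undecidability

We first treat sums of squares on noncompact real varieties.

**Proposition 5.1.** *Let $E\subset\mathbb Z$ be recursively enumerable. There are finitely many $h_j\in\mathbb Q[a,y_1,\dots,y_N]$, of degree at most $1$ in $a$ and at most $2$ in $y$, with the following properties. For $a\in\mathbb R$, let $J_a\subset\mathbb R[y]$ be the ideal they generate, and let $Z_a\subset\mathbb R^N$ be its zero set.*

(i) *$0\in Z_a$, and a polynomial that vanishes on $Z_a$ near $0$ vanishes on all of $Z_a$.*

(ii) *If $1+y_1$ agrees on $Z_a$ with a sum of squares, then $a\in E$.*

(iii) *If $a\in E$, then $1+y_1\in\Sigma+J_a$.*

Since $\Sigma+J_a$ is a finitely generated preordering, compactness cannot be dropped from Theorem A(3).

We will glue two cylinders over tori, twisting by an infinitesimal rotation. Growth restricts the terms of any sum of squares to a simple form, and the gluing then forces them to solve a differential equation.

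### 5.1 A differential equation

Encoding Diophantine equations in linear differential equations is a known device [DL, AP]. By the Davis–Putnam–Robinson–Matiyasevich theorem [Mt], there is an integer polynomial $P_0(\nu_1,\dots,\nu_{l-1})$ such that $E$ is the set of first coordinates of its integer zeros. For $\nu=(\nu_1,\dots,\nu_l)$ put
$$P(a,\nu)=(a-\nu_1)^2+P_0(\nu_1,\dots,\nu_{l-1})^2,\qquad Q(a,\nu)=P(a,\nu)P(a,-\nu)+\nu_l^2 .$$
For real $a$, the polynomial $Q(a,\cdot)$ has an integer zero exactly when $a\in E$.

Since $Q$ is even in $\nu$, the operator $D_a=Q(a,-i\partial_{\theta_1},\dots,-i\partial_{\theta_l})$ has real coefficients. It multiplies $e^{i\nu\cdot\theta}$ by $Q(a,\nu)$. So if $D_a$ kills a nonzero trigonometric polynomial, then $a\in E$. If $a\in E$, then $D_a$ kills some $\cos(\nu\cdot\theta)$ with $\nu\in\mathbb Z^l$.

Let $d=\deg_\nu Q$ and $\mathcal J=\mathbb R[\delta_1,\dots,\delta_l]/(\delta)^{d+1}$. Define $\lambda_a:\mathcal J\to\mathbb R$ by $\lambda_a(p)=(D_ap)(0)$. Since $\lambda_a(\delta_l^2)=-2$, its kernel is spanned by the elements
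$$p_\gamma=\delta^\gamma+\tfrac12\lambda_a(\delta^\gamma)\,\delta_l^2\qquad(|\gamma|\le d).$$
Their coefficients lie in $\mathbb Q[a]$.

### 5.2 Compatible pairs

Let $\mathbb T_1$ be the torus with angles $(\theta_1,\dots,\theta_l,\epsilon)$. Let $\mathbb T_2$ be the torus with angles $\theta_1,\dots,\theta_l$ and $\epsilon_\gamma$, $|\gamma|\le d$. Embed both in affine space by cosines and sines. Then $\mathbb R[\mathbb T_1]$ and $\mathbb R[\mathbb T_2]$ are the rings of real trigonometric polynomials.

Let $\mathcal T$ be the ring of real trigonometric polynomials in $\theta$, and put
$$C=(\mathcal T\otimes\mathcal J)[\tau]/(\tau^2)\ \times\ \mathbb R[\tau]/(\tau^2),\qquad\zeta=(0,\tau).$$
Taylor expansion in the nilpotent variables defines algebra homomorphisms $\varphi_j:\mathbb R[\mathbb T_j]\to C$:
$$\varphi_1(\alpha)=\bigl(\alpha(\theta+\delta,\tau),\ \alpha(0,\tau)\bigr),\qquad
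\varphi_2(\beta)=\bigl(\beta(\theta,(\tau p_\gamma)_\gamma),\ \beta(0,0)\bigr).$$
Extend them complex linearly. Call a pair $(\alpha,\beta)$ of complex trigonometric polynomials on $\mathbb T_1$ and $\mathbb T_2$ *compatible* if
$$\varphi_1(\alpha)=(1+i\zeta)\,\varphi_2(\beta).\tag{5}$$

**Lemma 5.2.** *If some compatible pair has $\alpha(0,0)\ne0$, then $a\in E$. If $a\in E$, there are finitely many compatible pairs $(\alpha_j,\beta_j)$ with $\sum|\alpha_j|^2=1$ and $\sum|\beta_j|^2=1$.*

*Proof.* Given a compatible pair, put $u=\partial_\epsilon\alpha(\cdot,0)$ and $v_\gamma=\partial_{\epsilon_\gamma}\beta(\cdot,0)$. The coefficient of $\tau$ in the first component of (5) gives
$$u(\theta+\delta)=\sum_\gamma v_\gamma(\theta)\,p_\gamma(\delta).\tag{6}$$
Applying $\lambda_a$ gives $D_au=0$. The second component of (5) gives $u(0)=i\alpha(0,0)$. So if $\alpha(0,0)\neq0$, then $u\ne0$ and $a\in E$.

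Now let $a\in E$, and take $u=\cos(\nu\cdot\theta)$ with $D_au=0$. Then $u(\theta+\delta)\in\mathcal T\otimes\ker\lambda_a$, so (6) holds for some $v_\gamma\in\mathcal T$. Put
$$b_1=u\sin\epsilon,\qquad b_2=\sum_\gamma v_\gamma\sin\epsilon_\gamma .$$
Both $\varphi_1(b_1)$ and $\varphi_2(b_2)$ lie in the square-zero ideal $\tau C$, and $\varphi_1(b_1)-\varphi_2(b_2)=\zeta$.

We need a polynomial substitute for $e^{iX}$. The polynomial $e_0(X)=1+iX-\frac12X^2-X^4$ satisfies
$$1-|e_0(X)|^2=X^4\bigl(\tfrac74-X^2-X^4\bigr)\qquad(X\in\mathbb R).$$
Choose an integer $R$ with $|b_1|,|b_2|\le R/2$ on the tori, and put $e(X)=e_0(X/R)^R$. Then $e(X)\equiv1+iX \pmod{X^2}$. Also $1-|e(X)|^2=X^4\psi(X)$, where the polynomial $\psi$ is positive on $[-R/2,R/2]$.

By Schmüdgen's theorem, $\psi(b_1)=\sum_j r_j^2$ in $\mathbb R[\mathbb T_1]$ and $\psi(b_2)=\sum_j s_j^2$ in $\mathbb R[\mathbb T_2]$. The pairs
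$$(e(b_1),e(b_2)),\qquad(b_1^2r_j,\,0),\qquad(0,\,b_2^2s_j)$$
are compatible and have the required sums. ∎

### 5.3 Proof of Proposition 5.1

*Construction.* Fix a presentation $C=\mathbb R[z]/\mathfrak a$ defined over $\mathbb Q$. Let $x$ and $x'$ be the ambient coordinates of $\mathbb T_1$ and $\mathbb T_2$. Introduce four more real variables, written $\xi=\xi_1+i\xi_2$ and $\eta=\eta_1+i\eta_2$. Define
$$\Phi:\mathbb R[x,x',z,\xi_1,\xi_2,\eta_1,\eta_2]\to C[\xi_1,\xi_2]$$
by $x\mapsto\varphi_1(x)$, $x'\mapsto\varphi_2(x')$, $z\mapsto z$, $\xi\mapsto\xi$ and $\eta\mapsto(1+i\zeta)\xi$.

Its kernel is generated by $\mathfrak a$ and by the differences between the variables $x,x',\eta_1,\eta_2$ and representatives of their images. So it has generators $c_1,\dots,c_r$ with coefficients in $\mathbb Q[a]$. Since $\zeta^2=0$, it also contains $c_0=|\eta|^2-|\xi|^2$.

Add coordinates $w=(w_0,\dots,w_r)$, and define
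$$Z'=\{x\in\mathbb T_1,\ w=0\},\qquad Z''=\{x'\in\mathbb T_2,\ w=(c_0,\dots,c_r)\},\qquad Z=Z'\cup Z''.$$
Coordinates that are not mentioned are free. The polynomial $q=|\xi|^2+w_0$ equals $|\xi|^2$ on $Z'$ and $|\eta|^2$ on $Z''$.

*The base point.* Follow $\Phi$ by projection to the second factor of $C$, and set $\tau=\xi=0$. The result is evaluation at a rational point that does not depend on $a$ and at which all $c_j$ vanish. Together with $w=0$, it gives a point $o\in Z'\cap Z''$ with $q(o)=0$.

Both $Z'$ and $Z''$ are connected real analytic manifolds. So a polynomial that vanishes on $Z$ near $o$ vanishes on $Z$.

*If $1+q=\sum H_j^2$ on $Z$, then $a\in E$.* On $Z'$ we have $H_j^2\le1+|\xi|^2$. So for fixed $x\in\mathbb T_1$, the polynomial $H_j$ is independent of $x',z,\eta$ and affine in $\xi_1,\xi_2$. The analogous statement holds on $Z''$. Thus
$$H_j|_{Z'}=A_j(x)+\operatorname{Re}(\alpha_j(x)\xi),\qquad H_j|_{Z''}=B_j(x')+\operatorname{Re}(\beta_j(x')\eta),$$
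with real trigonometric polynomials $A_j,B_j$ and complex ones $\alpha_j,\beta_j$.

Substituting $w=0$ and $w=(c_0,\dots,c_r)$ in $H_j$ gives two polynomials with the same image under $\Phi$. Comparing the terms linear in $\xi$ shows that $(\alpha_j,\beta_j)$ is compatible. Since $\sum_j\operatorname{Re}(\alpha_j\xi)^2=|\xi|^2$, some $\alpha_j(0,0)$ is nonzero. Lemma 5.2 gives $a\in E$.

*If $a\in E$, then $q$ agrees on $Z$ with a sum of squares.* Let $(\alpha,\beta)$ be compatible, and choose polynomial representatives. Then $\operatorname{Re}(\beta\eta)-\operatorname{Re}(\alpha\xi)$ lies in $\ker\Phi$, so it equals $\sum\mu_jc_j$ for some polynomials $\mu_j$.

The polynomial $\operatorname{Re}(\alpha\xi)+\sum\mu_jw_j$ equals $\operatorname{Re}(\alpha\xi)$ on $Z'$ and $\operatorname{Re}(\beta\eta)$ on $Z''$. Form these polynomials for all pairs $(\alpha_j,\beta_j)$ and $(i\alpha_j,i\beta_j)$ from Lemma 5.2. The sum of their squares is $|\xi|^2$ on $Z'$ and $|\eta|^2$ on $Z''$, as required.

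*Reduction to quadrics.* Let $X$ denote all the coordinates, translated so that $o=0$. Products of equations of $Z'$ and $Z''$ give equations of $Z$ in $\mathbb Q[a,X]$. These equations and $q$ vanish at $X=0$ for all $a$. So, for some $D$, they are rational linear combinations of the monomials $a^jX^\gamma$ with $0\le j\le D$ and $1\le|\gamma|\le D$.

Introduce a coordinate $y_{j,\gamma}$ for each such monomial, and impose
$$y_{0,\gamma+\gamma'}=y_{0,\gamma}\,y_{0,\gamma'},\qquad y_{j+1,\gamma}=a\,y_{j,\gamma}.$$
The equations of $Z$ become linear. Add one more coordinate $y_1$ with the equation $y_1=q$, which is now also linear. Let the $h_j$ be all these equations.

Then $Z_a$ is polynomially isomorphic to $Z$, with $0$ corresponding to $o$ and $y_1$ to $q$. This proves (i) and (ii).

If $a\in E$, there is $\sigma\in\Sigma$ such that $y_1-\sigma$ vanishes on $Z_a$. By the real Nullstellensatz, the negative of an even power of $y_1-\sigma$ lies in $\Sigma+J_a$. Identity (1) with $\varepsilon=1$ gives $1+y_1-\sigma\in\Sigma+J_a$. This proves (iii). ∎

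### 5.4 Proof of Theorem B

Let $n_0=N+1$, with $N$ from Proposition 5.1. For $n>n_0$, add further coordinates $y_j$ with the equations $y_j=0$.

Let $t,c,p$ describe the flat facet, and write $K=K(g)$ and $M=\mathrm{QM}(g)$. Choose rational affine coordinates $(t,y)$ centred at $p$, scaled so that $|y_1|\le\frac12$ on $K$. Put $\ell=1+y_1$ and
$$f_a=t\,\ell+\sum_jh_j(a,y)^2 .$$
This has degree at most $4$ in $(t,y)$ and at most $2$ in $a$. It is nonnegative on $K$ and vanishes at $p$.

The set $K$ has interior points near $p$, so $\operatorname{supp}M=0$. By Lemma 2.1, finite convergence is equivalent to $f_a\in M$.

*Suppose $f_a=\sigma_0+\sum\sigma_ig_i$ with $\sigma_i\in\Sigma$.* We look at first-order terms along the facet, as in [BSS, Example 5.7] and [Va].

Let $y\in Z_a$ be close to $0$. At $(0,y)$ we have $f_a=g_1=0$ and $g_i>0$ for $i\ge2$. So every $\sigma_i$ with $i\ne1$ vanishes there, and hence so does its gradient. Differentiating in $t$ gives
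$$1+y_1=c\,\sigma_1(0,y).$$
By Proposition 5.1(i) this holds on all of $Z_a$. By (ii), $a\in E$.

*Suppose $a\in E$.* By (iii), $\ell=\sigma+\sum q_jh_j$ with $\sigma\in\Sigma$. Choose $\varepsilon>0$ with $\varepsilon t\le1$ on $K$. For an integer $R\ge1$ put
$$\omega=(1-\varepsilon t)^{2R},\qquad \chi=\varepsilon\sum_{i=0}^{2R-1}(1-\varepsilon t)^i .$$
Then $1-\omega=t\chi$, and expanding shows that
$$f_a=t\,\omega\sigma+\sum_j\bigl(h_j+\tfrac12t\omega q_j\bigr)^2+t^2\Bigl(\chi\ell-\tfrac14\omega^2\sum_jq_j^2\Bigr).$$
The first two terms lie in $M$, since $t\in M$ and $\omega\sigma\in\Sigma$.

On $K$ we have $\chi\ge\varepsilon$, $\chi\ge2R\varepsilon\omega^2$ and $\ell\ge\frac12$. So the last bracket is at least
$$\chi\Bigl(\frac12-\frac{\sum_jq_j^2}{8R\varepsilon}\Bigr),$$
which is strictly positive on $K$ for large $R$. By Putinar's theorem the bracket lies in $M$. Hence $f_a\in M$. ∎

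## 6. Remarks

On the cube we may take $f_a=(1-x_1)(1+\frac12x_2)+\sum h_j^2$. Each of these polynomials has an evident Schmüdgen certificate. The undecidable question is whether the single product $(1-x_1)(1+\frac12x_2)$ can be removed from that certificate.

The algorithms of Theorem A use searches that are proved to end, and we give no bound on their running time. We have not tried to minimize the dimension $n_0$. We also do not know whether the elements of bounded degree in $\mathrm{PO}(g)$ always form a semialgebraic set when $K(g)$ is compact.
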